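\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper, margin=3cm]{geometry}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{cor*}{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\contr}{\mathbin{\lrcorner}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\inte}{int}

\title{Yang--Mills connections on open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

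\begin{document}

\maketitle

\begin{abstract}
We study the Yang--Mills equation on an arbitrary open Riemannian manifold $M$
of dimension at least nine. We prove a Runge theorem: an irreducible Yang--Mills
connection defined near a compact domain without holes is a limit of Yang--Mills
connections defined on all of $M$. As a corollary, every principal bundle over
$M$ with compact connected structure group carries a smooth Yang--Mills
connection. The Runge theorem holds in every dimension $d\geq3$ if one adds at
least $9-d$ adjoint Higgs fields.
\end{abstract}

\section{Introduction}

An \emph{open manifold} is a connected noncompact manifold without boundary.
Let $(M,g)$ be an open Riemannian manifold of dimension $n$, and let $P\to M$ be
a principal bundle with compact connected structure group $G$. The
\emph{Yang--Mills equation} for a connection $A$ on $P$ reads
\[
d_A^*F_A=0.
\]
We assume nothing about $g$ at infinity. Euclidean space and the interior of a
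conformally compact manifold are the first examples to keep in mind.

In the conformally compact case, Usula \cite{Usula} proved that a nondegenerate
Yang--Mills connection can be deformed so as to follow any small change of its
boundary value. He thereby confirmed an expectation of Witten \cite{Witten}, and
he proposed to develop the theory on more general complete manifolds; see
\cite{deLima,GLWZ} for later work. Such a theorem needs a solution to start
from, and those exhibited in \cite{Usula} are flat. Two basic questions remain.
Which bundles carry a smooth Yang--Mills connection? And which local solutions
are close to global ones?

For linear elliptic equations, the second question is answered by the
Lax--Malgrange form of Runge's theorem \cite{Lax,Malgrange}. For holomorphic
bundles over Stein manifolds, the analogous questions are answered by the
Oka--Grauert principle \cite{Grauert}. The closest result in gauge theory is
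Donaldson's Runge theorem for instantons \cite{Donaldson93} (see also
\cite{MT}, and \cite{Gournay} for pseudoholomorphic maps). It concerns a first
order equation in dimension four, and its proof glues in concentrated
instantons. For the second order equation, minimization produces smooth
solutions of the Dirichlet problem in dimension four \cite{Marini}. In higher
dimensions it leads to weak connections, which may be singular and need not live
on the given bundle \cite{PR,CR}. Smooth solutions have been obtained there from
special geometry \cite{Donaldson92}, by gluing along suitable minimal
submanifolds \cite{Brendle}, or by changing the metric \cite{Katagiri}. To our
knowledge, no existence theorem for an arbitrary metric and bundle was known in
any dimension above four, and no Runge theorem was known for the full nonabelian
equation.

We answer both questions when $n\geq9$. Say that a compact domain
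$\Omega\subset M$ has \emph{no holes} if no component of $M\setminus\Omega$ is
relatively compact. The precise form of the following result is Theorem
\ref{thm:main}.

\begin{thm*}
Let $n\geq9$, let $G$ be semisimple, and let $\Omega\subset M$ be a compact
domain with no holes. Every irreducible Yang--Mills connection on $P$ defined
near $\Omega$ is a limit, in $C^\infty(\Omega)$, of smooth Yang--Mills
connections on $P$ defined on all of $M$. If $\Omega$ is a ball, irreducibility
is not needed.
\end{thm*}

For instance, every Yang--Mills connection near a closed ball in Euclidean or
hyperbolic $n$-space is a limit of entire ones. We also obtain an Oka principle.

\begin{cor*}
Let $M$ be a connected Riemannian manifold of dimension $n\geq9$ which is either
open, or compact with nonempty boundary. Every principal bundle over $M$ with
compact connected structure group carries a smooth Yang--Mills connection.
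\end{cor*}

The proof is compatible with dimensional reduction. It therefore gives a Runge
theorem in every dimension $d\geq3$ for a connection coupled to at least $9-d$
adjoint Higgs fields (Corollary \ref{cor:higgs}). This covers the Euclidean
reductions of ten-dimensional Yang--Mills theory to these dimensions, including
the four-dimensional theory with six scalars which appears in holography. We do
not settle the pure Yang--Mills equation for $n\leq8$. As in Runge's theorem, we
have no control on the growth of the solutions at infinity.

The problem is to extend a solution, after a small change, across a bump
attached to its domain. If the solution were abelian, linear theory would do
this. We first replace its boundary values by rapidly oscillating ones, which
are abelian on each of many narrow strips. Between the strips we attach thin
\emph{fins}. They cut the bump into \emph{fingers}, each with abelian boundary
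values. We fill each finger with an abelian connection, and add a very large
Maxwell field which decays exponentially outside the finger. A large abelian
field often creates many negative modes of the Hessian \cite{NO}. Ours is
locally a sum of two self-dual fields in $4$-planes which share a line, and it
has the opposite effect. It gives a large mass to the nonabelian components, and
so acts on them as a Dirichlet condition. The construction of this field is the
reason for assuming $n\geq9$.

Several tools are borrowed. The use of a $4$-form to write the energy as a sum
of squares comes from higher-dimensional instantons \cite{CDFN,Tian}. The
Maxwell field is assembled from H\"ormander's complex WKB solutions
\cite{Hormander,Zworski}. The nondegeneracy argument follows Smale's proof of
the Morse index theorem \cite{Smale}, and unique continuation modulo gauge is
proved with a coupled PDE--ODE system, as in \cite{Kotschwar}.

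Section \ref{sec:background} collects the analytic tools and constructs the
Maxwell field. In Section \ref{sec:ym} we prove a general perturbation result,
apply it to the three steps just described, and deduce the main theorem.

\section{Geometric and analytic background}\label{sec:background}

From now on $n\geq9$, and $G$ is semisimple except in Corollary \ref{cor:oka}.
We fix an invariant inner product on its Lie algebra $\fg$, and write $\fg_P$
for the adjoint bundle. A \emph{domain} is a compact $n$-dimensional submanifold
with smooth boundary, not necessarily connected. Elements of $H^j_0$ are
extended by zero, and $\|\cdot\|_2$ is the $L^2$ norm. We put
$T=(\R/2\pi\mathbb Z)^{n-2}$, with coordinates $y_1,\dots,y_{n-2}$.

\subsection{Jacobi fields}

The first and second variations of the energy are
\[
\langle J_A,\beta\rangle=\int\langle F_A,d_A\beta\rangle,\qquad
Q_A(\alpha,\beta)=\int\langle d_A\alpha,d_A\beta\rangle
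+\langle F_A,[\alpha\wedge\beta]\rangle .
\]
We write $Q_A(\alpha)=Q_A(\alpha,\alpha)$. Gauge invariance gives
\begin{equation}\label{eq:gauge}
\langle J_A,d_Af\rangle=0,\qquad Q_A(d_Af,\beta)=-\langle J_A,[\beta,f]\rangle .
\end{equation}
If $A$ is Yang--Mills, a \emph{Jacobi field} is an $\alpha\in H^1_{loc}$ with
$Q_A(\alpha,\beta)=0$ for all $\beta\in C_c^\infty$. If $\alpha=d_Af$, we call
$f$ a \emph{potential} of $\alpha$. A connection is \emph{irreducible} if
$\fg_P$ has no nonzero parallel section over any open set.

We use the classical Carleman estimate \cite[Chapter VIII]{Hormander}. Let $L$
be an operator of Laplace type, and let $\psi$ have no critical points on the
closure of a relatively compact open set $O$. For $\lambda$ large and
$\tau\geq\tau_0(\lambda)$, the weight $E=\exp(\tau e^{\lambda\psi})$ satisfies
\begin{equation}\label{eq:carleman}
\tau^3\|Ev\|_2^2+\tau\|E\nabla v\|_2^2\leq C\|ELv\|_2^2,\qquad v\in C_c^\infty(O).
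\end{equation}

\begin{lem}\label{lem:uc}
Let $A$ be a smooth Yang--Mills connection on a connected open set $O$. A local
potential of a Jacobi field on $O$ can be continued along every path. It extends
to all of $O$ if $A$ is irreducible or $O$ is simply connected.
\end{lem}

\begin{proof}
Let $\alpha$ be the Jacobi field. Locally it becomes smooth after we subtract
$d_Af$, where $d_A^*d_Af=d_A^*\alpha$. So it is enough to show that, if $\alpha$
is smooth on a geodesic ball $\{r<r_1\}$, a potential $f$ on $\{r<r_0\}$ extends
to the whole ball. Extend $f$ by solving $\nabla_rf=\alpha(\partial_r)$, and
replace $\alpha$ by $\alpha-d_Af$. Put $\phi=d_A\alpha$ and
$Y=(\alpha,\nabla\alpha)$. They vanish for $r<r_0$. The Bianchi identity, the
Jacobi equation and $\alpha(\partial_r)=0$ give
\[
|\nabla^*\nabla\phi|+|\nabla_rY|\leq C(|\phi|+|\nabla\phi|+|Y|).
\]
Take $\psi=-r$ in \eqref{eq:carleman}. Integration by parts gives also
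$\tau\|Ev\|_2\leq C\|E\nabla_rv\|_2$. Apply the first inequality to $\phi$ and
the second to $Y$, both cut off near a sphere $r=r_2<r_1$. Add them, absorb the
lower order terms, and let $\tau\to\infty$. Since $E$ decreases with $r$, we get
$\alpha=0$ inside the cutoff region.
\end{proof}

The case $\alpha=0$ shows that $A$ is irreducible on $O$ as soon as it has no
parallel section on one ball. This condition is open in the $C^0$ topology.

\subsection{Conormal Sobolev spaces}

All our singular limits take place in at most three variables, and the
Yang--Mills equation is subcritical in dimension three. The following spaces
exploit this.

\begin{defn}
A finite family $\ZZ$ of smooth $G$-invariant vector fields on $P$ is
\emph{admissible} for a domain $\Omega$ if their projections are tangent to
$\partial\Omega$, and if near every point of $\Omega$ there are coordinates
$(x,y)\in\R^e\times\R^{n-e}$, with $e\leq3$, and a trivialization of $P$, in
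which each $\partial_{y_a}$ is the restriction of a member of $\ZZ$.
\end{defn}

The family acts on forms and connections by Lie derivatives, and $Z^I$ denotes a
product of $|I|$ of its members. Fix an integer $s\geq2n$. Let $H^j_\ZZ$ consist
of the sections $\alpha$ with $Z^I\alpha\in H^j(\Omega)$ for $|I|\leq s$. Smooth
sections are dense, by Friedrichs' lemma. In a chart, such a section is an $H^j$
function of $x$ with values in the algebra $H^s_y$. Products therefore behave as
in dimension three: $H^2_\ZZ$ is an algebra which acts on $H^1_\ZZ$ and
$H^0_\ZZ$, and $H^1_\ZZ\cdot H^1_\ZZ\subset H^0_\ZZ$.

\begin{lem}\label{lem:reg}
Let $A$ be a connection of class $H^1_\ZZ$ such that $J_A$ vanishes on
$H^1_0(\Omega)$. There are gauge transformations $\Phi$, equal to $1$ on
$\partial\Omega$ and arbitrarily close to $1$ in $H^2_\ZZ$, such that $\Phi^*A$
is smooth in the interior. If the pullback of $A$ to $\partial\Omega$ is smooth,
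then $\Phi^*A$ is smooth on $\Omega$.
\end{lem}

\begin{proof}
The operator $d_A^*d_A:H^2_\ZZ\cap H^1_0\to H^0_\ZZ$ is injective. For a smooth
connection it is invertible, as one sees by commuting with $\ZZ$. By smooth
approximation, the operator for $A$ is a compact perturbation of such an
operator, so it is invertible too. For smooth $A'$ close to $A$, the implicit
function theorem then gives $\Phi$ such that $a=\Phi^*A-A'$ satisfies
$d_{A'}^*a=0$.

A smooth test form with zero pullback to $\partial\Omega$ differs from an
element of $H^1_0$ by some $d_{\Phi^*A}f$. By \eqref{eq:gauge}, the equation
holds for such test forms as well. Thus $a$ is a weak solution of the relative
boundary value problem for the Hodge Laplacian of $A'$, with prescribed
tangential part. The right-hand side consists of a smooth term and terms of type
$a$, $a^2$, $a^3$, $a\nabla a$. These and their $\ZZ$-derivatives lie in
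$L^{3/2}_xL^2_y\subset(H^{1/2})^*$. Elliptic regularity, commuted with $\ZZ$,
gives $a\in H^{3/2}_\ZZ$, hence $a\in L^p$ for all $p<\infty$. The usual $L^p$
bootstrap now applies. It applies up to the boundary if the tangential data are
smooth.
\end{proof}

\subsection{Sums of two self-dual forms}

By a \emph{frame} in Euclidean $\R^n$ we mean three linearly independent unit
covectors $e,\xi_1,\xi_2$ with $e\perp\xi_j$, together with two oriented planes
of covectors $\Pi_1,\Pi_2$, orthogonal to each other and to $e,\xi_1,\xi_2$. Let
$\omega_j$ be the area form of $\Pi_j$. Let $\Lambda_j$ be the space of
self-dual $2$-forms of the $4$-plane with volume form
$e\wedge\xi_j\wedge\omega_j$. For a complex $2$-form $\phi$, define
\[
q(\phi)=|\phi|^2-\langle\Theta,\phi\wedge\bar\phi\rangle,\qquad
\Theta=e\wedge\xi_1\wedge\omega_1+e\wedge\xi_2\wedge\omega_2
-\langle\xi_1,\xi_2\rangle\,\omega_1\wedge\omega_2 .
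\]
For a real $1$-form $B$ we write $d_B=d+iB\wedge$.

\begin{lem}\label{lem:model}
Fix a frame.
\begin{enumerate}
\item The form $q$ is nonnegative, and its null space is spanned by
$\Lambda_1\oplus\Lambda_2$.
\item On a ball, suppose that $dB=F_1+F_2$, where $F_j$ is a nowhere vanishing
smooth section of $\Lambda_j$. If $W$ is a smooth complex $1$-form with
$q(d_BW)=0$, then $W=d_Bf$ for some function $f$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V=\operatorname{span}(e,\xi_1,\xi_2)$. The symmetric operator defined by
$\Theta$ preserves the summands $V\otimes\Pi_j$, $\Pi_1\otimes\Pi_2$ and
$(e\wedge V)\oplus\R\omega_1\oplus\R\omega_2$, and vanishes on their orthogonal
complement. On $V\otimes\Pi_j$ it is the Hodge star of the $j$-th $4$-plane,
extended by zero. On $\Pi_1\otimes\Pi_2$ its norm is
$|\langle\xi_1,\xi_2\rangle|<1$. On the last summand, for $\eta\in V$ orthogonal
to $e$,
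\[
q(e\wedge\eta+b_1\omega_1+b_2\omega_2)=|\eta-b_1\xi_1-b_2\xi_2|^2 .
\]
This proves the first claim.

Complete $e,\xi_1,\xi_2$ and bases of $\Pi_1,\Pi_2$ to a basis of covectors. In
the dual basis, let $\partial_0$ correspond to $e$, and let $X_j$ be the
$3$-plane corresponding to $\xi_j,\Pi_j$. Let $Y\supset X_2$ be the annihilator
of $e,\xi_1,\Pi_1$. Forms in $\Lambda_1\oplus\Lambda_2$ vanish on $Y\times X_1$,
and restriction to $X_j$ is injective on $\Lambda_j$. Put $F=dB$ and
$\phi=d_BW$. The identities $dF=0$ and $d_B\phi=iF\wedge W$ give
\[
\partial_v(F|_{X_1})=0,\qquad \nabla_v(\phi|_{X_1})=iW(v)F|_{X_1}\qquad(v\in Y).
\]
So $f=-i\langle\phi|_{X_1},F|_{X_1}\rangle/\bigl|F|_{X_1}\bigr|^2$ satisfies
$\nabla_vf=W(v)$. Subtracting $d_Bf$ preserves the hypothesis, so we may assume
$W|_Y=0$. Then $\phi|_{X_2}=0$, and $\phi$ takes values in
$\Lambda_1\otimes\mathbb C$. For $v\in X_2$ and any constant vector $v'$ we get
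$\nabla_v(W(v'))=\phi(v,v')=0$. The curvature along $X_2$ vanishes nowhere, so
$W(v')=0$.
\end{proof}

\subsection{Large Maxwell fields}

Let $(t,\sigma,y)$ be the coordinates of $\R^2\times T$, and put
$\D=\{t^2+\sigma^2\leq1\}\times T$. We write $\partial'$ for derivatives in
$y_2,\dots,y_{n-2}$.

\begin{prop}\label{prop:maxwell}
Let $g$ be a metric on $\R^2\times T$ which is standard outside a compact set.
After a $\sigma$-dependent change of the coordinates $y$, there are a function
$u$, with $u/t$ smooth and positive, and real $1$-forms $a=a_\tau$, for a
sequence $\tau\to\infty$, with the following properties on a fixed neighborhood
of $\D$.
\begin{enumerate}
\item $d^*da=0$, and
$|\nabla^j\partial'^Ia|\leq C_{j,I}\,\tau^{1+j}(1+\tau|t|)^{|I|}e^{\tau u}$.
\item There is a field of frames, with $e,\xi_1,\xi_2$ independent of $\tau$ and
$|\nabla\Theta|\leq C\tau^{1/2}$, such that
\[
da=\tau^2e^{\tau u}\bigl(F_1+F_2+O(\tau^{-1/2})\bigr),\qquad
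F_j\in\Lambda_j,\quad C^{-1}\leq|F_j|\leq C .
\]
\end{enumerate}
\end{prop}

\begin{proof}
\emph{The weight and the phases.} On $\{t=0\}$, make $y$ constant along the
gradient lines of $\sigma$. The functions $\sigma\pm y_1$ then have independent
differentials of equal length for the induced metric. Let $u_0=t\,h(\sigma,y)$,
with $h>0$ chosen so that $|du_0|$ equals this length on $\{t=0\}$. The
normalized gradient flow of $u_0$ is complete. Extend $\sigma,y$ from $\{t=0\}$
to first integrals $\hat\sigma,\hat y$ of this flow, and set
\[
\psi_{1,2}=\hat\sigma\pm\hat y_1,\qquad u=\lambda^{-1}(e^{\lambda u_0}-1),\qquad
\mu_j=|du|/|d\psi_j| .
\]
Fix a relatively compact neighborhood $O$ of $\D$. Take $\lambda$ so large that
\eqref{eq:carleman} holds for $\psi=u_0$, and $\langle du,d\mu_j\rangle>0$ on
$\overline O$. Since $\mu_j=1$ on $\{t=0\}$,
\begin{equation}\label{eq:tang}
\partial'^Iu,\ \partial'^I\psi_j,\ \partial'^I\mu_j=O(|t|)\qquad(|I|\geq1).
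\end{equation}
Put $e=du/|du|$ and $\xi_j=d\psi_j/|d\psi_j|$. The covector
$\zeta_j=du+i\mu_jd\psi_j=|du|(e+i\xi_j)$ is null for the complex bilinear
extension of $g$. As $n\geq9$, the Gram--Schmidt process applied to
$d\hat y_2,\dots,d\hat y_7$ gives six orthonormal $1$-forms orthogonal to
$e,\xi_1,\xi_2$. We assign three of them to each $j$. We now fix $j$, drop it
from the notation, and call these three forms $\theta_1,\theta_2,\theta_3$.

\emph{Single modes.} For a real parameter $\kappa$ put $\nu=\mu-\kappa$. We look
for formal series
\[
\varphi=u+i\kappa\psi+\sum_{r\geq2}c_r\nu^r,\qquad
b=\sum_{l,r\geq0}\tau^{-l}\nu^rb_{l,r},
\]
whose coefficients are smooth functions and $2$-forms on $\overline O$, such
that the Hodge Laplacian annihilates $e^{\tau\varphi}b$. The equation
$\langle d\varphi,d\varphi\rangle=0$ holds at order $\nu^0$. At order $\nu$ it
gives
\[
c_2=-\frac{\mu|d\psi|^2}{2\langle\zeta,d\mu\rangle},\qquad\text{so that}\quad
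\re c_2<0 .
\]
In the higher orders of this equation and of the transport equations, the new
unknown $c_{r+1}$ or $b_{l,r+1}$ appears with the nonzero factor
$2(r+1)\langle\zeta,d\mu\rangle$. So they can be solved recursively. We
prescribe $b_{l,0}=0$ for $l>0$ and $b_{0,0}=-|du|^{-2}du\wedge v$, where $v$ is
any smooth complex combination of the $\theta_i$. Sum the series by Borel's
lemma, and cut $b$ off to a region $|\nu|\leq\nu_0$ in which
$\re\varphi\leq u-c\nu^2$, with $c>0$. For $\tau\kappa\in\mathbb Z$ we obtain a
single-valued form $\beta_{\kappa,v}=e^{\tau\varphi}b$. Uniformly in $\kappa$,
$\Delta\beta_{\kappa,v}$ and all its derivatives are
$O(\tau^{-\infty})e^{\tau u}$, and
\[
dd^*\beta_{\kappa,v}=\tau^2e^{\tau u}\Bigl(e^{\tau(i\kappa\psi+c_2\nu^2)}\,
\zeta\wedge v+O(\tau^{-1/2})e^{-c\tau\nu^2/2}\Bigr).
\]

\emph{Superposition.} A sum of modes with a fixed $v$ would have zeros. We avoid
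them by letting the polarization move on the null cone. Fix a large $R$, let
$\tau=N^2/R$ with $N\in\mathbb N$, and put
\[
z=\frac{N\mu}{2R},\qquad G_p=e^{ipN\psi+2Rc_2(z-p)^2},\qquad
f_0=\sum_{p\text{ even}}G_p,\qquad f_1=\sum_{p\text{ odd}}G_p .
\]
An integer nearest to $z$ is at distance at most $1/2$ from it, while the others
of the same parity are at distance at least $3/2$. So for $R$ large,
$|f_0|+|f_1|$ lies between two positive constants independent of $N$. The
covector
\[
v=(f_0^2-f_1^2)\theta_1+i(f_0^2+f_1^2)\theta_2+2f_0f_1\theta_3
\]
is null, and $|v|^2=2(|f_0|^2+|f_1|^2)^2$. Moreover
$\nabla v=i\tau\mu\,d\psi\otimes v+O(\tau^{1/2})$. Hence the real and imaginary
parts of $v$ span an oriented plane $\Pi$ whose derivative is $O(\tau^{1/2})$.
The form $\re(\zeta\wedge v)$ is self-dual in
$\operatorname{span}(e,\xi)\oplus\Pi$, and its length is comparable to $1$.

With $\kappa_k=kN/\tau$ and $k=p+p'$, we have
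\[
G_pG_{p'}=e^{\tau(i\kappa_k\psi+c_2(\mu-\kappa_k)^2)}\,e^{Rc_2(p-p')^2}.
\]
Thus $v=\sum_ke^{\tau(i\kappa_k\psi+c_2(\mu-\kappa_k)^2)}v_k$, where the smooth
forms $v_k$ are independent of $\tau$ and depend only on $k$ modulo $4$. Let
$\beta$ be the sum of the forms $\beta_{\kappa_k,v_k}$, over all $k$ and both
values of $j$. It has $O(\tau^{1/2})$ nonzero terms.

By \eqref{eq:carleman} and duality, there is $\beta'$ with
$\Delta\beta'=\Delta\beta$ on $O$ and
$\|e^{-\tau u}\beta'\|_2=O(\tau^{-\infty})$. Interior estimates on balls of
radius $1/\tau$ give the same bound pointwise, with all derivatives, on a
smaller neighborhood of $\D$. The form $a=\re d^*(\beta-\beta')$ is harmonic and
coclosed, so $d^*da=0$. Property 2 holds with $F_j=\re(\zeta_j\wedge v)$, where
$v$ is the covector built for $j$. By \eqref{eq:tang}, each
$\partial'$-derivative of $\tau\varphi$ is $O(\tau|t|+\tau\nu^2)$. The Gaussian
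absorbs the powers of $\tau\nu^2$, and property 1 follows.
\end{proof}

\section{Yang--Mills connections}\label{sec:ym}

\subsection{Analytic preliminaries}

Each construction below takes place in a compact part of $M$. We embed that part
in a closed manifold $\hat M$, and extend the metric, the bundle and the
connection. The $H^{-1}$ norm is taken on $\hat M$. We use Stein's extension
operator \cite[Chapter VI]{Stein}. It is bounded on $H^1$ and $H^2$ of a
Lipschitz open set, with norms controlled by the Lipschitz character.

\begin{lem}\label{lem:korn}
Let $D$ be a Lipschitz open set and $A$ a Lipschitz connection. For every
$\alpha\in H^1_0(D)$ there is $f\in H^2_0(D)$ with
\[
\|\alpha-d_Af\|_{H^1}\leq C(\|d_A\alpha\|_2+\|\alpha\|_{H^{-1}}),\qquad
\|f\|_{H^1}\leq C\|\alpha\|_2 .
\]
The constant depends on $D$ only through its Lipschitz character.
\end{lem}

\begin{proof}
On $\hat M$ put $\varphi=(d_A^*d_A+1)^{-1}d_A^*\alpha$ and
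$\beta=\alpha-d_A\varphi$. Then $d_A^*\beta=\varphi$ and
$d_A\beta=d_A\alpha-[F_A,\varphi]$. On $E=\hat M\setminus\overline D$ we have
$d_A\varphi=-\beta$. Elliptic estimates give
$\|\varphi\|_{H^1}\leq C\|\alpha\|_2$ and
\begin{equation}\label{eq:hodge}
\|\varphi\|_2+\|\beta\|_{H^1}+\|\varphi\|_{H^2(E)}
\leq C(\|d_A\alpha\|_2+\|\alpha\|_{H^{-1}}),
\end{equation}
with $C$ independent of $D$. Let $f$ be $\varphi$ minus the Stein extension of
$\varphi|_E$.
\end{proof}

A \emph{finger} of a domain $\Omega$ is a subset $U$, together with an
identification of a neighborhood of $U$ in $\Omega$ with $\D\cap\{t>-t_0\}$,
under which $U=\D\cap\{t\geq0\}$. Its \emph{wall} is $\D\cap\{t=0\}$. The rest
of its boundary lies in $\partial\Omega$.

\begin{defn}
A \emph{configuration} $(\Omega,A)$ consists of a domain, finitely many disjoint
fingers, and a Lipschitz connection. Writing $D$ for the closure of the
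complement of the fingers, we require the following.
\begin{enumerate}
\item $A$ is smooth and Yang--Mills on $D$.
\item Near each finger $U$ there is a trivialization of $P$ in which $A|_U$ is
smooth and takes values in a Cartan subalgebra $\ft$, which may depend on $U$.
\item Either $D$ is connected and $A|_D$ is irreducible, or there are no fingers
and $A$ is irreducible on each component of $\Omega$ which is not a ball.
\end{enumerate}
\end{defn}

Near a finger we write $\alpha=\alpha^0+\alpha^\perp$ according to
$\fg=\ft\oplus\ft^\perp$, and speak of the \emph{neutral} and \emph{charged}
parts. Let $\HH\subset H^1_0(\Omega)$ and $\GG\subset H^2_0(\Omega)$ be the
spaces of $\fg_P$-valued $1$-forms and $0$-forms whose charged part vanishes on
the fingers. Smooth compactly supported elements whose charged part vanishes
near the fingers are dense. So \eqref{eq:gauge} shows that $d_A\GG$ lies in the
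kernel of $Q_A$ on $\HH$. The configuration is \emph{nondegenerate} if $d_A\GG$
is the whole kernel.

\begin{lem}\label{lem:dent}
Choose a small ball in each component of the part of $\partial\Omega$ outside
the fingers. Every configuration can be made nondegenerate by pushing these
balls inward by an arbitrarily small amount.
\end{lem}

\begin{proof}
An element of $\HH$ is the sum of neutral forms supported near the fingers and
of an element of $H^1_0(D)$. By Lemma \ref{lem:korn}, its distance from $d_A\GG$
is at most $C(\|d_A\alpha\|_2+\|\alpha\|_2)$. Hence
$\|\alpha\|_{H^1}\leq C\|\alpha\|_2$ whenever $\alpha\perp d_A\GG$ and
$Q_A(\alpha)=0$. By Rellich's theorem, the subspaces of $\HH/d_A\GG$ on which
$Q_A$ vanishes have bounded dimension.

Let $\Omega_r$, $r\geq0$, be the decreasing family of dented domains, with
spaces $\HH_r,\GG_r$. Suppose that $r_1<r_2<\cdots$ are finitely many degenerate
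values, with kernel elements $\alpha_i\notin d_A\GG_{r_i}$. The form $Q_A$
vanishes on their span. It suffices to show that they are independent modulo
$d_A\GG$, for then only finitely many values are degenerate.

Suppose $\sum c_i\alpha_i=d_Af$ with $f\in\GG$; we may assume $c_1=1$. Then
$f=0$ outside $\Omega_{r_1}$, and $\alpha_1=d_Af$ on a shell
$\Omega_{r_1}\setminus\Omega_r$ with $r>r_1$. By Lemma \ref{lem:uc},
$\alpha_1=d_Af_1$ on $D\cap\Omega_{r_1}$, where $f_1\in H^2$ equals $f$ on the
shell. On $\partial\Omega_{r_1}$ outside the fingers, $d_Af_1$ has zero trace.
So $|f_1|$ is locally constant there, and it vanishes because each component
contains a dent. On a wall, $\alpha_1^\perp$ and $A^\perp$ have zero trace. So
$|f_1^\perp|$ is constant on the wall, and it vanishes because the wall meets
$\partial\Omega$. The first derivatives of $f_1$, respectively $f_1^\perp$, then
have zero trace too.

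Therefore $f_1$ extends to an element of $\GG_{r_1}$: into each finger, extend
its charged part by zero and its neutral part by Stein's operator. The kernel
element $\alpha=\alpha_1-d_Af_1$ is neutral and supported in the fingers, so
$0=Q_A(\alpha)=\|d\alpha\|_2^2$. Since $H^1(U,\partial U;\R)=0$, we get
$\alpha\in d_A\GG_{r_1}$, a contradiction.
\end{proof}

\subsection{Gauge fixing}

We will use the following scheme three times. Let $\Omega_k$ be domains in a
fixed compact set, and let $A_k$ be Lipschitz connections. Write $d_k=d_{A_k}$
and $Q_k=Q_{A_k}$. Give the space of $1$-forms $\HH_k=H^1_0(\Omega_k)$ a Hilbert
norm $\|\cdot\|_k$ which induces its topology and dominates
$\|\alpha\|_2+\|d_k\alpha\|_2$ uniformly in $k$. Except in Proposition
\ref{prop:fin}, this will be the \emph{standard norm}
\[
\|\alpha\|_{A_k}^2=\|\nabla_{A_k}\alpha\|_2^2+\|\alpha\|_2^2 .
\]
Give the space of $0$-forms $\GG_k=H^2_0(\Omega_k)$ the norm
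$\|f\|_k=\|d_kf\|_k$. By the Kato and Poincar\'e inequalities,
$\|f\|_2\leq C\|d_kf\|_2$.

The Coulomb gauge is not adapted to our limits. As a slice we use instead the
orthogonal complement of $d_k\GG_k$ in $\HH_k$. Define a symmetric operator
$L_k$ from $\HH_k\oplus\GG_k$ to its dual by
\[
\langle L_k(\alpha,f),(\beta,h)\rangle
=Q_k(\alpha,\beta)+(d_kf,\beta)_k+(\alpha,d_kh)_k .
\]
Let $(\Omega,A)$ be a nondegenerate configuration with $\Omega\subset\Omega_k$.
Below, ``bounded'' means bounded uniformly in $k$, and $\rightharpoonup$ denotes
weak convergence in $L^2$. The hypotheses are meant to hold along every
subsequence.

\begin{itemize}
\item[(H1)] The forms $Q_k$ are bounded. Each $\beta\in\HH$ is bounded in
$\HH_k$, and $\|d_kh-d_Ah\|_k\to0$ for $h\in\GG$. If $\alpha_k$ is bounded and
$\alpha_k\rightharpoonup\alpha$, then $\alpha\in\HH$, and
\[
Q_k(\alpha_k,\beta)\to Q_A(\alpha,\beta),\qquad
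(\alpha_k,\beta)_k\to(\alpha,\beta)_A\qquad(\beta\in\HH).
\]
If moreover $\alpha_k\in d_k\GG_k$, then $\alpha\in d_A\GG$.
\item[(H2)] If $\alpha_k$ is bounded, $\alpha_k\rightharpoonup0$ and
$Q_k(\alpha_k)\to0$, then the distance in $\HH_k$ from $\alpha_k$ to $d_k\GG_k$
tends to zero.
\end{itemize}

\begin{lem}\label{lem:inverse}
Under (H1) and (H2), $L_k$ has a bounded inverse for large $k$.
\end{lem}

\begin{proof}
Otherwise, by symmetry, there are unit vectors with $L_k(\alpha_k,f_k)\to0$.
Along a subsequence, $\alpha_k\rightharpoonup\alpha\in\HH$ and
$d_kf_k\rightharpoonup d_Af$ with $f\in\GG$. By (H1), $\alpha\perp d_A\GG$ and
$Q_A(\alpha,\beta)+(d_Af,\beta)_A=0$ for all $\beta\in\HH$. Taking $\beta=d_Af$
gives $d_Af=0$, and then $\alpha=0$ by nondegeneracy. Testing with
$(\alpha_k,-f_k)$ gives $Q_k(\alpha_k)\to0$. The projection of $\alpha_k$ to
$d_k\GG_k$ tends to zero, so (H2) gives $\|\alpha_k\|_k\to0$. Testing with
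$(d_kf_k,0)$ now gives $\|f_k\|_k\to0$, a contradiction.
\end{proof}

Next, let $\ZZ$ be admissible for all $\Omega_k$. Assume that all the Lie
derivatives $Z^IA_k$ are Lipschitz, and that $L_k$ varies smoothly under the
flows of $\ZZ$. Let $w=w_k\geq1$ be a smooth symmetric endomorphism of $\fg_P$
which commutes with $\ZZ$. We will have $w=1$ except in Subsection
\ref{sub:wall}. On $\HH_k$, $\GG_k$, their duals and $L^2$, define
\[
\tn{v}=\sum_{|I|\leq s}\|w^{s-|I|}Z^Iv\| ,
\]
using the norm of the space in question. Let $L_k^I$ denote the iterated
commutators of $L_k$ with $\ZZ$. They are obtained by differentiating its
coefficients.

\begin{itemize}
\item[(H3)] For $0\leq r\leq s$ and $1\leq|I|\leq s$, the operators
$w^rL_k^{-1}w^{-r}$ and $w^rL_k^Iw^{-r-1}$ are bounded.
\item[(H4)] For $\alpha,\beta\in\HH_k$ and $2$-forms $\phi\in L^2$, the maps
giving $d_k\alpha,[\alpha\wedge\beta]\in L^2$ and
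$d_k^*\phi,[\alpha\contr\phi]\in\HH_k^*$ are bounded for the norms $\tn{\cdot}$.
Also $\|[\alpha,f]\|_k\leq C\tn{\alpha}\,\|f\|_k$.
\item[(H5)] $\tn{J_{A_k}}\to0$.
\end{itemize}
Here $[\alpha\contr\cdot]$ is the adjoint of $[\alpha\wedge\cdot]$.

\begin{prop}\label{prop:perturb}
Under (H1)--(H5), for large $k$ there are $\alpha_k\in\HH_k$ with
$\tn{\alpha_k}\to0$ such that $J_{A_k+\alpha_k}$ vanishes on $\HH_k$.
\end{prop}

\begin{proof}
Since $L_k$ varies smoothly under the flows, its inverse preserves
differentiability along $\ZZ$. The difference $L_kZ^Iv-Z^IL_kv$ is a sum of
terms $L_k^JZ^{I'}v$ with $|I'|<|I|$. So (H3) and induction on $|I|$ show that
$L_k^{-1}$ is bounded for $\tn{\cdot}$. We have
$J_{A_k+\alpha}=J_{A_k}+Q_k(\alpha,\cdot)+N_k(\alpha)$, where
\[
N_k(\alpha)=\tfrac12d_k^*[\alpha\wedge\alpha]
+\bigl[\alpha\contr(d_k\alpha+\tfrac12[\alpha\wedge\alpha])\bigr].
\]
By (H4), (H5) and the contraction principle, the equation
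$L_k(\alpha,f)=(-J_{A_k}-N_k(\alpha),0)$ has a solution with
$\tn{(\alpha,f)}\to0$. It satisfies
$\langle J_{A_k+\alpha},\beta\rangle+(d_kf,\beta)_k=0$ for all $\beta\in\HH_k$.
Take $\beta=d_kf+[\alpha,f]$. The first term vanishes by \eqref{eq:gauge}, so
$\|f\|_k^2\leq C\tn{\alpha}\|f\|_k^2$. Hence $f=0$.
\end{proof}

We say that $A$ is \emph{approximated} by connections of some kind if, for every
compact $K\subset\inte D$ and every $r$, it is a limit of such connections in
$C^r(K)$. In each application we will have $A_k=A$ near $K$, and we can choose
$\ZZ$ to span the tangent spaces near $K$, and $s>r+n$. Proposition
\ref{prop:perturb} and Lemma \ref{lem:reg} then give smooth Yang--Mills
connections converging to $A$ in $C^r(K)$.

\begin{rem}\label{rem:standard}
Suppose that the norm is standard, $w=1$, and (H1), (H2) hold. Then (H3) and
(H4) follow from these \emph{coefficient bounds}, for $|I|\geq1$: bracketing
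with $Z^IA_k$ is bounded $\GG_k\to\HH_k$ and $\HH_k\to L^2$, and bracketing with
$Z^IF_{A_k}$ is bounded $\HH_k\to\HH_k^*$.

Indeed, these bounds control all the commutators. For the products, Kato's
inequality bounds the function $x\mapsto\|\alpha(x,\cdot)\|_{L^2_y}$ in $H^1$,
hence in $L^6$, by $\|\alpha\|_k$. In each term of the Leibniz rule we put one
factor in $L^\infty_y$, at the cost of $n$ derivatives, and use H\"older's
inequality in $x$. Likewise $x\mapsto\|f(x,\cdot)\|_{L^2_y}$ is bounded in
$W^{1,6}\subset L^\infty$ by $\|f\|_k$, which gives the last part of (H4).
\end{rem}

\subsection{Two boundary value problems}

We first make the boundary values piecewise abelian.

\begin{prop}\label{prop:osc}
Let $(\Omega,A)$ be a nondegenerate configuration without fingers. Let
$(-2,2)\times T$ be an open subset of $\partial\Omega$ over which $P$ is
trivial. Then $A$ is approximated by smooth Yang--Mills connections on $\Omega$
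whose pullback to $[-1,1]\times T$ has, in a suitable trivialization, the form
$\sum\gamma_i\otimes X_i$. Here $X_i\in\fg$, and the real $1$-forms $\gamma_i$
are supported over disjoint closed subintervals of $(-1,1)$.
\end{prop}

\begin{proof}
Let $x_1$ be the coordinate on $(-2,2)$. For this proof, make $y$ constant along
the gradient lines of $x_1$ in $\partial\Omega$. Add a coordinate $x_2\leq0$
such that, along $\partial\Omega=\{x_2=0\}$, the vector $\partial_2$ is normal
and $|\partial_2|=|\partial_1|$. Trivialize $P$ by parallel transport along the
$x_1$-lines. The pullback of $A$ is then $\sum\gamma^i\otimes X_i$, where
$(X_i)$ is a basis of $\fg$ and the $\gamma^i$ are combinations of the $dy_a$.

Choose smooth $1$-periodic functions $\chi_i$ of mean $1$, with disjoint
supports which avoid $\mathbb Z$. Let $h_i$ be the exponentially decaying
harmonic extension of $\chi_i-1$ to the lower half-plane. With a fixed cutoff
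$\eta$ equal to $1$ near $[-1,1]\times\{0\}$, put
\[
A_k=A+c_k,\qquad c_k=\eta(x)\sum_ih_i(kx)\,\gamma^i(x_1,y)\otimes X_i .
\]
This connection has boundary values of the required form. Take $\ZZ$ to consist
of the $\partial_{y_a}$ near the support of $\eta$. The following estimates also
hold for all $y$-derivatives.

We have $|x_2||c_k|+x_2^2|\nabla c_k|\leq C/k$. By Hardy's inequality on $H^1_0$
and $H^2_0$, the standard norms, $d_k$ and $Q_k$ converge in operator norm to
those of $A$, and the coefficient bounds hold. This gives (H1), and (H2) follows
from Lemma \ref{lem:korn}. Remark \ref{rem:standard} gives (H3) and (H4).

In $d_{A_k}^*F_{A_k}$, consider the terms in which two derivatives fall on
$h_i(kx)$. They cancel if the metric coefficients are replaced by their values
at $x_2=0$, because $h_i$ is harmonic and $\gamma^i\perp dx_1,dx_2$ there. Hence
$|d_{A_k}^*F_{A_k}|\leq Cke^{-k|x_2|}$. Hardy's inequality gives
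$\tn{J_{A_k}}=O(k^{-1/2})$.
\end{proof}

Next we attach fins. Let $\Sigma\subset M\setminus\inte\Omega$ be a compact
two-sided hypersurface which meets $\partial\Omega$ transversally, along a union
of components of $\partial\Sigma$. The other components form its \emph{free
boundary}. Extend $\Sigma$ by a short collar inside $\Omega$ to a hypersurface
$\Sigma^+$. Choose product coordinates $(x_1,z)$ near $\Sigma^+$, with
$\partial_1$ tangent to $\partial\Omega$. Near $\partial\Sigma$ write
$z=(x_2,y)$, with $y\in\partial\Sigma$; at the junction, $\Omega=\{x_2\leq0\}$.
Let $\Omega_\epsilon$ be $\Omega\cup([-\epsilon,\epsilon]\times\Sigma)$, with
each corner rounded within distance $\epsilon/2$ by a fixed profile in the
variables $(x_1,x_2)$, scaled by $\epsilon$.

\begin{prop}\label{prop:fin}
Let $(\Omega,A)$ be a nondegenerate configuration without fingers. Extend $A$
continuously to a neighborhood of $\Sigma$, so that it is smooth on the
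complement of $\inte\Omega$. Suppose that $\fg_P|_\Sigma$ has no nonzero
parallel section which vanishes on the free boundary. Then, as $\epsilon\to0$,
$A$ is approximated by smooth Yang--Mills connections on $\Omega_\epsilon$ which
have the same pullback to $\partial\Omega_\epsilon$ as $A$.
\end{prop}

\begin{proof}
We take $A_k=A$ and $\Omega_k=\Omega_\epsilon$, with $\epsilon=\epsilon_k\to0$.
Identify the fibres of $P$ along the $x_1$-lines, using a smooth connection
which equals $A$ outside $\Omega$. Near $\Sigma^+$ we take $\ZZ$ to consist of
$x_1$-independent fields tangent to $\Sigma^+$. On the collar and near
$\partial\Sigma$ we allow only fields in the variables $y$, independent of
$x_2$. Write $\alpha_1=\alpha(\partial_1)$.

\emph{The norm.} We modify the standard norm on the strip
$[-\epsilon,\epsilon]\times\Sigma^+$. There we use a product metric, and we
multiply the single component $\nabla_1\alpha_1$ by $\epsilon$. To the square of
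the norm we add
\[
\epsilon^{-1}\int_{\Sigma^+}|\alpha_1(\epsilon,z)-\alpha_1(-\epsilon,z)|^2\,dz .
\]
Then $\|\alpha\|_k\leq C\|\alpha\|_{H^1}$. The flows of $\ZZ$ preserve the strip
and its product structure, so their derivatives act boundedly on this inner
product. The added term prevents a jump in the limit. Hence weak limits of
bounded sequences lie in $H^1(\hat M)$ and are supported in $\Omega$. This gives
(H1). Given (H2), we also have (H3).

For (H4), we replace the Sobolev inequalities of Remark \ref{rem:standard} by
the elementary inequalities on $\R^2$
\[
\|hh'\|_2\leq C(\|h\|_2+\|\partial_2h\|_2)(\|h'\|_2+\|\partial_1h'\|_2),\qquad
\sup|h|\leq C\sum_{i,j\leq1}\|\partial_1^i\partial_2^jh\|_2 .
\]
The first controls every product of two components except $\alpha_1\beta_1$,
which does not occur in $[\alpha\wedge\beta]$. The second bounds $f$ in
$L^\infty_xL^2_y$. In the norm of $[\alpha,f]$, the product
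$\alpha_1\nabla_1f$ is controlled off the strip by the ordinary Sobolev
inequality. On the strip it carries the factor $\epsilon$, which pays for one
derivative $\partial_1$. The added term is controlled because the jump of $f$
across the strip is $O(\epsilon^{1/2})\|f\|_k$ in $L^\infty_{x_2}L^2_y$.

The functional $J_A$ is the sum of an integral over
$\Omega_\epsilon\setminus\Omega$ and an integral over
$\partial\Omega\cap\inte\Omega_\epsilon$. Both sets have measure $O(\epsilon)$,
and the trace on the second is controlled by $\partial_2$. So
$\tn{J_A}=O(\epsilon^{1/2})$.

\emph{Proof of (H2).} Let $\alpha=\alpha_k$ be as in (H2). It tends to zero in
$L^2$, except possibly for $\alpha_1$ near $\Sigma^+$. So
$[\alpha\wedge\alpha]\to0$ in $L^1$, and $\|d_A\alpha\|_2\to0$. Put
$h(z)=\int_{-2\epsilon}^{2\epsilon}\alpha_1\,dx_1$ for $z\in\Sigma$. It vanishes
on the free boundary, and
\[
|d_Ah|\leq C\int_{-2\epsilon}^{2\epsilon}(|d_A\alpha|+\epsilon|\alpha|)\,dx_1 .
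\]
The hypothesis on $\Sigma$ gives a Poincar\'e inequality, so
$\|h\|_{H^1}=o(\epsilon^{1/2})$. Extend $h$ to $H^1_0(\Sigma^+)$ with the same
bound. Let $\vartheta_0$ be a smooth function which rises from $0$ to $1$ on
$[-\frac12,\frac12]$ and is constant on either side. The form
$h\,d(\vartheta_0(x_1/\epsilon))$ tends to zero in $\HH_k$. After subtracting
it, we may assume that $h=0$ on $\Sigma$.

Write $\alpha=d_A\varphi+\beta$ as in Lemma \ref{lem:korn}, and let
$E=\hat M\setminus\Omega_\epsilon$. By \eqref{eq:hodge}, $\beta\to0$ in $H^1$
and $\|\varphi\|_{H^2(E)}\to0$. It suffices to find an extension
$\tilde\varphi$ of $\varphi|_E$ which tends to zero in $H^2(\hat M)$, since then
$\alpha-d_A(\varphi-\tilde\varphi)\to0$ in $H^1$. Using a fixed partition of
unity, we need only do this near $\Sigma$.

There, let $E_\pm$ consist of the points of $E$ at which $\pm x_1>0$ or $z$ lies
beyond the free boundary. These sets are uniformly Lipschitz, so
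$\varphi|_{E_\pm}$ have extensions $\varphi_\pm\to0$ in $H^2$. Let
$\delta=(\epsilon^2+x_2^2)^{1/2}$ in $\Omega$ and $\delta=\epsilon$ elsewhere.
Put
\[
v=\varphi_+-\varphi_-,\qquad\tilde\varphi=\varphi_-+\vartheta_0(x_1/\delta)\,v .
\]
Then $\tilde\varphi=\varphi$ on $E$. It remains to show that $\delta^{-1}d_Av$
and $\delta^{-2}v$ tend to zero in $L^2$ of the region
$S=\{|x_1|\leq2\delta\}$.

The forms $\beta_\pm=\beta+d_A\varphi_\pm$ tend to zero in $H^1$ and vanish on
$E_\pm$. On $S$, the distance to $E_\pm$ is at most $C\delta$. By Hardy's
inequality, $\delta^{-1}\beta_\pm\to0$ in $L^2(S)$. This settles
$d_Av=\beta_+-\beta_-$. For $z\in\Sigma$, the condition $h=0$ gives
\[
v(-2\epsilon,z)=\varphi_+(-2\epsilon,z)-\varphi_+(2\epsilon,z)
+\varphi(2\epsilon,z)-\varphi(-2\epsilon,z)
=-\int_{-2\epsilon}^{2\epsilon}\beta_+(\partial_1)\,dx_1 .
\]
Together with the bound on $d_Av$, this shows that $\delta^{-2}v\to0$ in
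$L^2(S\setminus\Omega)$. Along the curves $x_1/\delta=\text{const}$ we use
Hardy's inequality in the form
\[
\int_{x_2<0}\delta^{-3}|v|^2\,dx_2\leq C\int_{x_2<\epsilon}\delta^{-1}|d_Av|^2\,dx_2
+C\epsilon^{-3}\int_0^\epsilon|v|^2\,dx_2 .
\]
Integrating over the curves gives the claim in $S\cap\Omega$.
\end{proof}

\subsection{Filling the fingers}\label{sub:wall}

\begin{prop}\label{prop:wall}
If $(\Omega,A)$ is a nondegenerate configuration, then $A$ is approximated by
smooth Yang--Mills connections on the whole interior of $\Omega$.
\end{prop}

\begin{proof}
We describe the construction near one finger $U$; it is carried out near all of
them at once. We may take $t_0$ as small as we like. Put
$O=\D\cap\{t>-t_0\}$, extend the metric to $\R^2\times T$, and apply Proposition
\ref{prop:maxwell}. On $\{t\geq-t_0/2\}$ we take $\ZZ$ to consist of the fields
$\partial'$, so that $x=(t,\sigma,y_1)$. Note that $A^\perp$ and its
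$\ZZ$-derivatives vanish for $t\geq0$, and are $O(|t|)$ for $t\leq0$.

\emph{Step 1: the approximate solution.} Since $A^\perp=0$ on the wall, the
Yang--Mills equation on $D$ shows that the pullback of $(\star F_A)^0$ to the
wall, taken from the side of $D$, is closed. Pull it back to $U$ by the
projection along $\partial_t$, and call the result $\star\Psi$. By Stokes'
theorem, for $\beta\in H^1_0(O)$,
\begin{equation}\label{eq:JA}
\langle J_A,\beta\rangle=\int_U\langle F_A-\Psi,d\beta^0\rangle
\pm\int_{t=0}\langle\beta^\perp\wedge\star F_A|_D\rangle .
\end{equation}

We remove the first term by linear Runge approximation. We claim that, for every
$2$-form $\phi\in C_c^\infty(\{t>0\})$, the form $d^*\phi$ is a limit in
$C^\infty(U)$ of forms $d^*db$ with $b\in C_c^\infty(\{t>0\})$. Indeed, let $v$
be a distribution supported in $U$ which annihilates all the $d^*db$. Then $dv$
is harmonic on $\{t>0\}$ and vanishes outside $U$. By unique continuation it
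vanishes on $\{t>0\}$, so $v$ annihilates $d^*\phi$. The claim follows from the
Hahn--Banach theorem.

Cutting $F_A-\Psi$ off near $t=0$ changes it little in $H^0_\ZZ(U)$. So there
are $\ft$-valued forms $b_k\in C_c^\infty(\{t>0\})$ such that
\begin{equation}\label{eq:neutral}
\beta\longmapsto\int_U\langle F_A-\Psi+db_k,d\beta^0\rangle
\end{equation}
tends to zero in the dual of $H^1_0(O)$, together with its $\ZZ$-derivatives of
order at most $s$. Fix a regular element $X\in\ft$, and a cutoff $\chi_0(t)$
supported in $t>-t_0/2$ and equal to $1$ for $t\geq-t_0/4$. Put
\[
A_k=A+c_k,\qquad c_k=b_k+\chi_0\,a_\tau\otimes X .
\]
Since $u>0$ on the support of $b_k$, we can choose $\tau=\tau_k\to\infty$ so
fast that $b_k$ and its first $k$ derivatives are bounded by $e^{\tau u}$. Then
$b_k$ does not affect the estimates of Proposition \ref{prop:maxwell}. We use
the standard norm.

\emph{Step 2: the mass.} Decompose $\ft^\perp$ into root planes, and identify
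each with $\mathbb C$. On a root plane, $d+c_k$ acts as $d_B$, where $B$ is a
nonzero multiple of $\chi_0a_\tau$ plus a component of $b_k$. Define a length
scale
\[
\ell=\tau^{-1}e^{-\tau u/2}\quad(t\geq0),\qquad \ell=\tau^{-1}+|t|\quad(t\leq0).
\]
Let $V_p$ be the ball with centre $p$ and radius $\min(\ell(p),\tau^{-1})$. Fix
$R$, take points $p_k\in O$ with $t(p_k)\geq-4R/\tau$, and rescale $V_{p_k}$ to
unit size. By Proposition \ref{prop:maxwell}, along a subsequence, the frames
converge on $2V_{p_k}$ to a constant frame, and $B$ converges smoothly modulo
gauge to a connection as in Lemma \ref{lem:model}. These limits have no parallel
sections, so a uniform Poincar\'e inequality holds on the balls.

Intersecting balls have comparable radii, so we can sum over a cover with
bounded overlap. On $t\geq0$ this bounds $\ell^{-1}\alpha^\perp$ in $L^2$. There
we also have $\ell^{-2}|f^\perp|\leq C|[F_{A_k},f]|=C|d_kd_kf|$. Hardy's
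inequality in $t$, applied to $|\alpha^\perp|$ and $|f^\perp|$, carries these
bounds to $t\leq0$. We obtain
\begin{equation}\label{eq:mass}
\|\ell^{-1}\alpha^\perp\|_{L^2(O)}\leq C\|\alpha\|_k,\qquad
\|\ell^{-2}f^\perp\|_{L^2(O)}\leq C\|f\|_k .
\end{equation}

\emph{Step 3: (H1) and (H5).} We have
$F_{A_k}=F_A+dc_k+[A^\perp\wedge c_k]$. The second term is neutral and
$O(\ell^{-2})$. The third is supported in $t\leq0$ and is
$O(\tau|t|e^{\tau u})$. So $Q_k$ is bounded, by \eqref{eq:mass}.

On $t\leq0$ we have $|\nabla^jc_k|\leq C\ell^{-1-j}$, and
$\ell^{1+j}|\nabla^jc_k|\to0$ pointwise for $t<0$. If $\alpha_k$ is bounded,
then it is bounded in $H^1(D)$, while $\alpha_k^0$ and $|\alpha_k^\perp|$ are
bounded in $H^1(O)$, and $\alpha_k^\perp\to0$ in $L^2(U)$. So weak limits lie in
$\HH$, and the convergence is strong in $L^2$. If $\alpha_k=d_kf_k$, the same
argument applies to $f_k$, and the limit lies in $d_A\GG$. For $\beta\in\HH$ and
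$h\in\GG$, the functions $\beta^\perp/t$, $\nabla h^\perp/t$ and $h^\perp/t^2$
are in $L^2$ and vanish on $U$. By dominated convergence, all the terms in (H1)
in which $c_k$ or $dc_k$ acts on $\beta$ or $h$ tend to zero. The remaining
terms converge by weak convergence. This proves (H1).

In $\langle J_{A_k},\beta\rangle$, the term
$\int\langle d(\chi_0a_\tau)\otimes X,d\beta^0\rangle$ is exponentially small,
because $d^*da_\tau=0$. Apart from this term and \eqref{eq:neutral}, formula
\eqref{eq:JA} leaves an expression bounded by a constant times
\[
\int_{t=0}|\beta^\perp|+\int_{t\leq0}e^{\tau u}
\Bigl(\tau|t|\,|d_k\beta|+(\tau+\tau^2|t|)\,|\beta^\perp|\Bigr).
\]
By \eqref{eq:mass} and the trace inequality on $0\leq t\leq1/\tau$, this is
$O(\tau^{-1/2})\|\beta\|_k$. Applying $\ZZ$ only adds powers of $1+\tau|t|$. The
weight $w$ chosen next is the identity on $t\leq0$ and on neutral parts, so (H5)
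follows.

\emph{Step 4: (H3) and (H4), given (H2).} Let $h\geq0$ be smooth, with $h(r)=0$
for $r\leq0$ and $h(r)=r$ for $r\geq1$. Let $w$ be multiplication by
$\hat w=\exp(\Lambda h(\tau t-R'))$ on charged parts over $U$, and the identity
otherwise. For $\Lambda$ large and any fixed $R'$, Proposition
\ref{prop:maxwell} gives
\[
\ell\,|Z^Ic_k|+\ell^2|\nabla Z^Ic_k|\leq C\hat w^{1/3}.
\]
These forms are neutral, so they act only on charged parts. Also $Z^IA$ and
$\nabla_{A_k}Z^IA$ are bounded. By \eqref{eq:mass}, the coefficient bounds of
Remark \ref{rem:standard} hold with a loss of $w^{1/3}$. Each term of $L_k^I$
contains at most three such coefficients, so it loses at most $w$.

The derivatives of $\log\hat w$ of order $j=1,2$ are $O(\tau^j)$, and are
supported where $\tau\ell\leq e^{-cR'}$. By \eqref{eq:mass}, conjugation by
$w^r$ preserves the bounds just obtained, and
$\|w^rL_kw^{-r}-L_k\|\leq Ce^{-cR'}$. For $R'$ large, Lemma \ref{lem:inverse}
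gives (H3).

For (H4) we argue as in Remark \ref{rem:standard}, using
$|w^r[Y,Y']|\leq C(|w^rY||Y'|+|Y||w^rY'|)$. Consider a term of the Leibniz rule.
If the factor without the weight carries at least $n$ derivatives, put the
weighted factor in $L^\infty_y$. Otherwise put the unweighted factor there. In
both cases $\tn{\cdot}$ contains the required power of $w$.

\emph{Step 5: (H2).} Call a sequence \emph{null} if it is bounded and tends to
zero in $L^2$. Call it \emph{negligible} if it is also of the form
$d_kf_k+o(1)$ in $\HH_k$, with $f_k\in\GG_k$. In that case $f_k$ and $d_kf_k$
tend to zero in $L^2$. Hence negligibility is preserved when we multiply by a
fixed cutoff, and when we replace $A_k$ by $c_k$ on $O$. On null sequences, the
latter change alters $Q_k$ by $o(1)$. Moreover
$Q_k(\alpha_k)=\sum Q_k(\chi_i\alpha_k)+o(1)$ for fixed cutoffs with
$\sum\chi_i^2=1$.

We may therefore treat three kinds of null sequences separately: those supported
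where $A_k=A$, neutral ones in $O$, and root components $W\in H^1_0(O)$ for the
connection $B$. For each we show that $\liminf Q_k\geq0$, and that $Q_k\to0$
implies negligibility. For the first two kinds this follows from Lemma
\ref{lem:korn}. The rest of the proof concerns $W$.

Choose a cutoff $\chi(t)$, equal to $1$ for $t\geq-\tau^{-7/8}$ and to $0$ for
$t\leq-\tau^{-3/4}$, with $|t\chi'|\leq C/\log\tau$. Put
\[
Q^+(W)=\int\chi\,q(d_BW)+(1-\chi)|d_BW|^2\geq0 .
\]
Regard $\Theta$ as a symmetric operator on $2$-forms. Proposition
\ref{prop:maxwell} and Lemma \ref{lem:model} give, uniformly,
\[
|\nabla(\chi\Theta)|=o(\ell^{-1}),\qquad|(1-\chi\Theta)\,dB|=o(\ell^{-2}).
\]
For any connection $A'$ we have the identity
\[
d\langle\alpha\wedge d_{A'}\alpha\rangle
=\langle d_{A'}\alpha\wedge d_{A'}\alpha\rangle
+\langle F_{A'}\wedge[\alpha\wedge\alpha]\rangle .
\]
Pair it with $\chi\Theta$, integrate by parts, and use \eqref{eq:mass}. For
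bounded $W$ and $f$ we get
\begin{equation}\label{eq:squares}
Q_{c_k}(W)=Q^+(W)+o(1),\qquad Q^+(d_Bf)=o(1),
\end{equation}
where the second statement uses $d_Bd_Bf=if\,dB$. It remains to show that a null
sequence with $Q^+(W)\to0$ is negligible.

\emph{Inside the finger.} Fix $R$ and $\delta>0$. We claim that there is $C$
such that, for large $k$ and all $p\in O$ with $t(p)\geq-4R/\tau$, every $W$
admits $f_p$ with
\begin{equation}\label{eq:local}
\|W-d_Bf_p\|_{H^1(\frac32V_p)}\leq\delta\|W\|_{H^1(2V_p)}
+C\Bigl(\int_{2V_p}q(d_BW)\Bigr)^{1/2}.
\end{equation}
Here the norms are covariant and are taken after rescaling. If the claim fails,
we obtain forms of norm $1$ on the rescaled balls, with $q(d_BW)\to0$ in $L^1$,
whose distance from the image of $d_B$ on $\frac32V_p$ exceeds $\delta$. Solving
a Dirichlet problem, we subtract a bounded $d_Bf$ so that $d_B^*W=0$. We still
have $q(d_BW)\to0$. For a constant frame, $\int q(dW)=\int|dW|^2$ on compactly
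supported forms, so the limiting system is elliptic. A subsequence therefore
converges strongly in $H^1(\frac32V_p)$ to a smooth solution of $q(d_BW)=0$.
This contradicts Lemma \ref{lem:model}.

The rescaled curvature is bounded below, so $\|f\|_{H^2}\leq C\|d_Bf\|_{H^1}$ on
any open subset of $2V_p$. This has two consequences. First, $W$ vanishes
outside $\D$, so there $f_p$ is controlled in $H^2$ by the right-hand side of
\eqref{eq:local}. After subtracting an extension across the smooth boundary of
$\D$, we may assume that $f_p=0$ on $V_p\setminus\D$. Second, the differences
$f_p-f_{p'}$ are controlled in the same way on overlaps.

Patch the $f_p$ with a partition of unity adapted to the balls, whose sum is $1$
on $t\geq-3R/\tau$. We obtain $f\in H^2_0(O)$ such that $d_Bf$ is null, and
$W'=W-d_Bf$ satisfies
\[
\int_{t\geq-2R/\tau}|\nabla_BW'|^2+\ell^{-2}|W'|^2\leq C_R\,\delta^2+o(1).
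\]
Let $\delta\to0$ slowly with $k$, and cut $W'$ off in
$-2R/\tau\leq t\leq-R/\tau$. By \eqref{eq:squares}, we are reduced to a null
sequence with $Q^+(W)\to0$ which lies in $H^1_0(O_R)$, where
$O_R=O\cap\{t<-R/\tau\}$.

\emph{Outside the finger.} On $O_R$ we have
$|t||B|+t^2|\nabla B|\leq\eta$, where $\eta\to0$ as $R\to\infty$. By Hardy's
inequality and \eqref{eq:squares}, $\|dW\|_2^2\leq C\eta\|W\|_{H^1}^2+o(1)$.
Apply Lemma \ref{lem:korn} on $O_R$ to the trivial connection, and use Hardy's
inequality again. We find $f\in H^2_0(O_R)$ such that $d_Bf$ is null and
\[
\|W-d_Bf\|_k\leq C\eta^{1/2}\|W\|_k+o(1),
\]
with $C$ independent of $R$. Choose $R$ from the start so that
$C\eta^{1/2}\leq\frac12$. The sequence $W-d_Bf$ is again null, lies in
$H^1_0(O_R)$, and has $Q^+\to0$. Iterating, we see that the upper limit of the
distance from $W$ to $d_BH^2_0$ is at most $2^{-j}\limsup\|W\|_k$ for every $j$.
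This proves (H2), and Proposition \ref{prop:perturb} applies.
\end{proof}

\subsection{Approximation and existence}

We now combine the three constructions.

\begin{lem}\label{lem:bump}
Let $A$ be a smooth irreducible Yang--Mills connection on a connected domain
$\Omega$. Let $(-2,2)\times(-1,3)\times T$ be an open subset of $M$ over which
$P$ is trivial, and which meets $\Omega$ in $\{x_2\leq0\}$. Let $K'$ be a
compact subset of the interior of $\Omega\cup([-1,1]\times[0,1]\times T)$. Then
$A$ is approximated by Yang--Mills connections whose domains contain a
neighborhood of $K'$.
\end{lem}

\begin{proof}
Before each of the three steps we apply Lemma \ref{lem:dent}. We take the dents
so small that they miss $K'$ and the compact set on which we approximate. In the
first two steps we also keep them away from $[-1,1]\times\{0\}\times T$. Close
approximations remain irreducible.

By Proposition \ref{prop:osc}, we may assume that the boundary values of $A$
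over $[-1,1]$ are $\sum\gamma_i\otimes X_i$, as described there. After a gauge
transformation which is the identity on $\partial\Omega$ and is supported near
it, $A(\partial_2)=0$ along this part of the boundary. Extend $A$ to $x_2\geq0$
independently of $x_2$.

Choose points $-1=p_0<\dots<p_m=1$ which separate the supports of the
$\gamma_i$, and let $\Sigma=\bigcup_i\{p_i\}\times[0,2]\times T$. Each component
has a free boundary, so Proposition \ref{prop:fin} gives a solution on
$\Omega_\epsilon$. The closures of the components of
$([-1,1]\times[0,1]\times T)\setminus\Omega_\epsilon$ are sets $U_i$, each the
product of $T$ with a planar region bounded by a smooth U-shaped arc and a
segment. On $U_i\cap\partial\Omega_\epsilon$, the solution has boundary values
in $\R X_i$. A gauge transformation as before makes its normal component vanish
there. It then extends continuously by a smooth $\R X_i$-valued form on $U_i$.

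Remove from $\Omega_\epsilon\cup\bigcup U_i$ the parts of the fins with $x_2>1$,
and round the two outer corners. We obtain a configuration with fingers $U_i$,
whose interior contains $K'$. Proposition \ref{prop:wall} concludes the proof.
\end{proof}

\begin{thm}\label{thm:main}
Let $(M,g)$ be an open Riemannian manifold of dimension $n\geq9$, let $G$ be
compact, connected and semisimple, and let $P\to M$ be a principal $G$-bundle.
Let $\Omega\subset M$ be a domain with no holes, possibly empty. Let $A$ be a
smooth Yang--Mills connection on $P$ near $\Omega$, irreducible on each
component of $\Omega$ which is not a ball. Then, for every $r\in\mathbb N$ and
$\epsilon>0$, there is a smooth irreducible Yang--Mills connection $A'$ on $P$,
defined on all of $M$, with $\|A'-A\|_{C^r(\Omega)}<\epsilon$.
\end{thm}

\begin{proof}
We show that a solution defined near a domain $\Omega_0$ can be extended, up to
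an arbitrarily small error in $C^r(\Omega_0)$, over collars and over handles of
index at most $n-1$. Fix $Y_1,Y_2$ which generate $\fg$ \cite{Kuranishi}.

\emph{Collars.} Let the solution be irreducible. Let $\rho\in\R$ be the
coordinate of a bicollar of $\partial\Omega_0$; we want to reach
$\{\rho\leq1\}$. Since $(-2,2)\times T$ embeds in $\R^{n-1}$, there is a finite
partition of unity $(\chi_j)$ on $\partial\Omega_0$ in which each $\chi_j$ is
supported in the part $(-1,1)\times T$ of such a set, contained in a ball. Put
$\rho_j=\chi_1+\dots+\chi_j$. A solution near $\{\rho\leq\rho_{j-1}\}$ is
defined on $\{\rho\leq\rho_{j-1}+\delta\}$ for some $\delta>0$. Lemma
\ref{lem:bump}, with $x_2=\rho-\rho_{j-1}-\delta$, approximates it by solutions
near $\{\rho\leq\rho_j\}$. After finitely many steps we have covered the collar.

\emph{Handles of index $0$.} Rescale a small ball to unit size, so that its
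metric is nearly Euclidean. The form
$\gamma=x_1(Y_1\,dx_2+Y_2\,dx_3)$ is a coclosed solution of the Euclidean
Maxwell equation, and the Hodge Laplacian on $1$-forms with relative boundary
conditions is invertible on the ball. The implicit function theorem in Coulomb
gauge gives Yang--Mills connections $\delta(\gamma+o(1))$, as $\delta$ and the
radius tend to zero. Their curvature components generate $\fg$, so they are
irreducible.

\emph{Handles of index $1\leq j\leq n-1$.} Enlarge $\Omega_0$ slightly within
the domain of the solution. The part of the core outside the enlarged domain
lies on a hypersurface $\Sigma\cong D^j\times S^{n-j-1}$, the boundary of a tube
around a parallel disc. Extend the connection so that, near one point of each
component of $\Sigma$, its pullback is $Y_1\,dz_1+Y_2\,dz_2$. The holonomy
algebra there is the ideal generated by $[Y_1,Y_2]$, which is $\fg$. So
$\fg_P|_\Sigma$ has no nonzero parallel section. Lemma \ref{lem:dent} and
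Proposition \ref{prop:fin} give a solution near the union of $\Omega_0$ and the
core. From a thin handle we reach the given one by a collar.

Proposition \ref{prop:fin} allows reducible solutions on balls. If $A$ is
reducible on a ball of $\Omega$, join that ball by a $1$-handle to a small ball
carrying an irreducible solution. By Lemma \ref{lem:uc}, the resulting
approximation is irreducible. So we may assume that $A$ is irreducible.

Since $\Omega$ has no holes, $M$ has an exhaustion by domains
$\Omega=\Omega_0\subset\Omega_1\subset\cdots$, each obtained from the previous
one by adding a collar and at most one handle, of index at most $n-1$. This is
the standard removal of the local maxima of a proper Morse function; cf.\
\cite{Phillips}. We construct inductively irreducible solutions $A_i$ near
$\Omega_i$, with $A_0=A$ and
$\|A_{i+1}-A_i\|_{C^{r+i}(\Omega_i)}<2^{-i-1}\epsilon$. They converge smoothly
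on compact sets to a Yang--Mills connection on $P$. If the errors are chosen
small enough, the limit is irreducible.
\end{proof}

\begin{cor}\label{cor:oka}
Let $M$ be a connected Riemannian manifold of dimension $n\geq9$, either open or
compact with nonempty boundary. For every compact connected Lie group $G$, every
principal $G$-bundle over $M$ carries a smooth Yang--Mills connection.
\end{cor}

\begin{proof}
In the compact case, attach an open collar and extend the metric and the bundle.
So let $M$ be open, and let $Z_0$ be the identity component of the centre of
$G$. A connection on $P$ is the same as a pair of connections on $P/Z_0$ and
$P/[G,G]$, and it is Yang--Mills if both are. The first bundle has semisimple
structure group, and Theorem \ref{thm:main} applies with $\Omega=\emptyset$. The
second is a torus bundle. Let $F$ be the curvature of a connection $A$ on it.
The Hodge Laplacian is surjective on the smooth forms of an open manifold
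\cite{Malgrange}, so $F=\Delta\beta$. The connection $A-d^*\beta$ has the
coclosed curvature $d^*d\beta$.
\end{proof}

Finally, consider a connection $A$ and sections $\Phi_1,\dots,\Phi_m$ of
$\fg_P$, with the energy
\begin{equation}\label{eq:higgs}
\int|F_A|^2+\sum_i|d_A\Phi_i|^2+\sum_{i<j}\bigl|[\Phi_i,\Phi_j]\bigr|^2 .
\end{equation}
Call $(A,\Phi)$ irreducible if no nonzero local parallel section of $\fg_P$
commutes with all the $\Phi_i$, and the same remains true of local parallel
sections upstairs; that is, if $A+\sum\Phi_i\,d\theta_i$ is an irreducible
connection over $M\times(S^1)^m$.

\begin{cor}\label{cor:higgs}
Let $M$ be an open Riemannian manifold of dimension $d\geq3$, let $G$ be
compact, connected and semisimple, and let $d+m\geq9$. Every irreducible
critical point of \eqref{eq:higgs} defined near a domain with no holes is a
$C^\infty$ limit, on that domain, of critical points defined on all of $M$.
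Every principal $G$-bundle over $M$ carries a smooth irreducible critical point.
\end{cor}

\begin{proof}
The critical points are the $(S^1)^m$-invariant Yang--Mills connections over
$M\times(S^1)^m$. We repeat the proof of Theorem \ref{thm:main}, using a handle
decomposition of $M$. We take all domains, dents and fins to be products with
$(S^1)^m$, and all trivializations and extensions to be invariant. We write
$T=(S^1)^{d-2}\times(S^1)^m$, with $y_1$ a coordinate of the first factor. On
handles of index $0$ we take $\Phi=0$.

The coordinate changes and the modes in Proposition \ref{prop:maxwell} respect
the torus action. The form $\beta'$ in that proposition, the forms $b_k$, and
the connection $A'$ in Lemma \ref{lem:reg} can be averaged over the torus. The
contraction in Proposition \ref{prop:perturb} and the gauge fixing in Lemma
\ref{lem:reg} then commute with the action. So every connection we construct is
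invariant.
\end{proof}

\end{document}
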